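\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Stieltjes' conjecture on the common zeros of\\ Legendre polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two Legendre polynomials of different degrees are shown to have no common zero
other than $0$, as was conjectured by Stieltjes in 1890. The degree at which the
three-term recurrence relation is started is treated as a parameter, on which the
solutions depend continuously in the $2$-adic metric. This leads to an exact
formula for the $2$-adic valuation of one Legendre polynomial at a zero of
another one.
\end{abstract}

\section{Introduction}
In a letter to Hermite of 1890, Stieltjes \cite{St} raised two arithmetic
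questions about the Legendre polynomials $P_n$. Both have become known as his
conjectures. One says that $P_m$ and $P_n$ ($m\ne n$) never vanish at the same
point $x\ne0$. The other, which is stronger, says that $P_{2n}(x)$ and
$P_{2n+1}(x)/x$ are irreducible over $\mathbb Q$. This paper proves the first
conjecture.

\begin{theorem}\label{main}
If $m\ne n$ and $P_m(x)=P_n(x)=0$, then $x=0$.
\end{theorem}

Thus two different Gauss--Legendre quadrature rules share no node, except possibly
the midpoint. On the sphere $S^2$, a parallel other than the equator is a nodal
line of a zonal harmonic for at most one degree. Furthermore, averaging over
circles of angular radius $\theta\in(0,\pi)$ multiplies the spherical harmonics of
degree $n$ by $P_n(\cos\theta)$. So for $\theta\ne\pi/2$ the kernel of this
operator in $L^2(S^2)$ is either zero or the space of harmonics of a single degree.

Most earlier work concerns irreducibility. Holt \cite{Ho}, Ille \cite{Il} and
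Wahab \cite{Wa} proved it for various special degrees, such as those close to a
prime or to a power of $2$. See Cullinan \& Hajir \cite{CH} for a survey and for
results on the Galois groups. These results give Theorem \ref{main} when the larger
degree has one of the special forms. The common zeros themselves were studied by
Mangoubi \& Weller Kadets \cite{MW}, who bounded the number of degrees up to a
given size for which $P_n$ vanishes at a fixed $x\ne0$. To my knowledge the
conjecture has remained open for general $m$ and $n$.

The method shares with Koornwinder's treatment \cite{Ko} of the Askey scheme the
use of continuity of the recurrence coefficients in a parameter.
There the argument is translated and dilated in such a way that the recurrence
coefficients stay continuous up to the boundary of the parameter space. The
polynomials near the boundary are then controlled by the family found on the
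boundary. Legendre polynomials have no parameter, but one is obtained by starting
their recurrence at degree $c$. I will measure $c$ in the $2$-adic metric. Then the
positive integers accumulate at the boundary point $c=0$, where the Legendre
recurrence reappears. As a result, at a zero $x$ of a Legendre polynomial, the
sequence $P_0(x),P_1(x),\ldots$ falls into blocks which, after normalization, are
all close to the first block. The difference between two blocks can be computed to
first order, and it turns out to exclude a second vanishing term.

Three classical ideas are used as well. The $2$-adic Newton polygon of $P_n$ is
due to Wahab \cite{Wa}. The use of $p$-adic continuity in the index for locating
the zeros of a recurrence sequence goes back to Skolem \cite{Sk}. Finally, we need
K\"ursch\'ak's observation \cite{Ku} that a segment of the harmonic series has a
single $2$-adically dominant term. Everything needed is proved below, apart from
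standard facts on Legendre polynomials, binomial coefficients and Newton polygons.

Section 2 introduces the parameter and an identity which compares two of its
values. Section 3 collects the $2$-adic background. The precise result, which
contains Theorem \ref{main}, is stated in section 4 and proved in sections 5 and 6.
Some remaining problems are listed in section 7.

\section{The basic principle}
Translate and dilate the argument by $x=1+2y$, and put
\begin{equation}\label{explicit}
p_n(y):=P_n(1+2y)=\sum_{k=0}^n\binom{n+k}{2k}\binom{2k}{k}y^k
=\sum_{k=0}^n\binom nk\binom{n+k}{k}y^k
\end{equation}
(see \cite[Ch.~IV]{Sz}). Put $p_{-1}:=0$. For any sequence write
$\nabla Z_k:=Z_k-Z_{k-1}$. For an integer $c\ge0$ consider the recurrence relation
\begin{equation}\label{rec}
(c+k+1)\,\nabla Z_{k+1}-(c+k)\,\nabla Z_k=2\,(2c+2k+1)\,y\,Z_k .
\end{equation}
We call $c$ its {\em parameter}. This is the recurrence relation of the associated
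Legendre polynomials. Since $(l+1)P_{l+1}=(2l+1)xP_l-lP_{l-1}$, it is satisfied by
$Z_k=p_{c+k}(y)$ for all $k\ge-c$.

If $c\to\infty$ in the real sense, then \eqref{rec} tends to the Chebyshev
recurrence $Z_{k+1}+Z_{k-1}=2xZ_k$. This limit is of little help, because Chebyshev
polynomials do have common zeros. We will instead let $c$ tend to $0$ in the
$2$-adic sense. The coefficients in \eqref{rec} are linear in $c$, and so Green's
formula expresses the dependence on $c$ exactly.

\begin{proposition}\label{green}
Let $U$ and $V$ satisfy \eqref{rec} for $k\ge k_0$, with parameters $c$ and $d$,
respectively. Put
\[
W_k:=(d+k)\,U_k\nabla V_k-(c+k)\,V_k\nabla U_k .
\]
Then, for $k\ge k_0$,
\begin{equation}\label{G}
W_k=W_{k_0}+(d-c)\sum_{a=k_0+1}^{k}
\big(\nabla U_a\nabla V_a+4y\,U_{a-1}V_{a-1}\big).
\end{equation}
In particular, if $c=d$ then $W_k=(c+k)(U_{k-1}V_k-U_kV_{k-1})$ is independent
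of $k$.
\end{proposition}

\begin{proof}
Substitute $U_{k+1}=U_k+\nabla U_{k+1}$ and $V_{k+1}=V_k+\nabla V_{k+1}$ in
$W_{k+1}$, and apply \eqref{rec}:
\begin{align*}
W_{k+1}&=(d-c)\nabla U_{k+1}\nabla V_{k+1}
+U_k\big((d+k)\nabla V_k+2(2d+2k+1)yV_k\big)\\
&\qquad-V_k\big((c+k)\nabla U_k+2(2c+2k+1)yU_k\big)\\
&=W_k+(d-c)\big(\nabla U_{k+1}\nabla V_{k+1}+4y\,U_kV_k\big).\qedhere
\end{align*}
\end{proof}

\section{Legendre polynomials and the $2$-adic valuation}
Fix an extension $v$ of the $2$-adic valuation to the field of algebraic numbers,
with $v(2)=1$ and $v(0)=\infty$. Call $\xi$ {\em integral} if $v(\xi)\ge0$ and a
{\em unit} if $v(\xi)=0$. The congruence $\xi\equiv\eta\pmod{2^h}$ means that
$v(\xi-\eta)\ge h$. Rational units are $\equiv1\pmod 2$. Other units need not be,
since $v$ takes fractional values.

Let $\sigma(k)$ be the number of ones in the binary expansion of $k$. Recall that
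\begin{equation}\label{kummer}
v\left(\binom{k+l}{k}\right)=\sigma(k)+\sigma(l)-\sigma(k+l).
\end{equation}

\begin{proposition}[Wahab \cite{Wa}]\label{wahab}
Let $n=2^{i_1}+\cdots+2^{i_\rho}$ with $i_1>\cdots>i_\rho\ge0$. Then, for each $j$,
exactly $2^{i_j}$ zeros of $p_n$ have valuation $-2^{-i_j}$.
\end{proposition}

\begin{proof}
Let $\gamma_k$ be the coefficient of $y^k$ in $p_n$. Put $n_0:=0$ and
$n_j:=2^{i_1}+\cdots+2^{i_j}$. The binomial coefficient $\binom n{n_j}$ is odd, and
$\sigma(n+n_j)=\sigma(2n_j)+\sigma(n-n_j)=\rho$. So $v(\gamma_{n_j})=j$ by
\eqref{kummer} and the second sum in \eqref{explicit}. If $n_j<k\le n$, then the
first sum gives $v(\gamma_k)\ge\sigma(k)=j+\sigma(k-n_j)\ge j+1$. Hence the Newton
polygon has the vertices $(n_j,j)$. Its sides have horizontal lengths $2^{i_j}$ and
slopes $2^{-i_j}$.
\end{proof}

{\em From now on $x=1+2y$ is a fixed zero of $P_m$ with $x\ne0$, and $p_l$ stands
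for the number $p_l(y)$.} By Proposition \ref{wahab}, a zero of valuation $-1$
occurs only for odd $m$, and it is then unique. It is therefore the zero
$-\frac12$, which corresponds to $x=0$. It follows that
\begin{equation}\label{setup}
v(y)=-1/q,\qquad q=2^i\ge2,\qquad m=c+q+r,
\end{equation}
where $c\ge0$ is a multiple of $2q$ and $0\le r<q$. The letters $q,i,c,r$ keep this
meaning in the rest of the paper. For a multiple $d\ge0$ of $2q$ put
\[
e(d):=\sigma(d)-d/q .
\]

\begin{proposition}\label{size}
Let $d\ge0$ be a multiple of $2q$. Then
\begin{align*}
v(p_l)&=e(d)&&(d\le l<d+q),\\
v(p_l)&\ge e(d)&&(d+q\le l<d+2q),\\
v(p_l)&\ge e(d)+1&&(-1\le l<d).
\end{align*}
\end{proposition}

\begin{proof}
We have $p_l=\prod(1-y/\eta)$, where $\eta$ runs over the zeros of the polynomial
\eqref{explicit} of degree $l$. Consider the $2^j$ factors which belong to a term
$2^j$ of the binary expansion of $l$. For these $v(y/\eta)=2^{-j}-2^{-i}$. Their
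product has valuation $0$ if $j<i$, valuation $\ge0$ if $j=i$, and valuation
$1-2^j/q$ if $j>i$. This gives the first two lines. If $d>0$ then
$\sigma(d)\le\sigma(d-2q)+1$, so $e(d-2q)\ge e(d)+1$. This gives the third line.
\end{proof}

The first $q+1$ values will serve as the model for all later ones. We write
$u_k:=p_k$ for them.

\begin{proposition}\label{model}
The numbers $u_0,\ldots,u_q$ are integral, and
\begin{gather}
v(u_k-1)\ge\tfrac12,\qquad u_k^2\equiv1\pmod2\qquad(0\le k<q),\label{u1}\\
v(1+u_{q-1}u_{a-1}u_a)=\tfrac12\qquad(0<a<q,\ a\ne q/2).\label{u2}
\end{gather}
\end{proposition}

\begin{proof}
Use the first sum in \eqref{explicit}. The number $\binom{2h}{h}y^h$ has valuation
$\sigma(h)-h/q$. This is $0$ for $h=0$ and $h=q$, it is $\frac12$ for $h=q/2$, and
it exceeds $\frac12$ for all other $h$ between $0$ and $q$. Let $\kappa$ be this
number for $h=q/2$. Its coefficient $\binom{k+q/2}{q}$ in $u_k$ is zero for $k<q/2$
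and odd for $q/2\le k<q$. Hence
\[
v(u_k-1)>\tfrac12\quad(0\le k<q/2),\qquad
v(u_k-1-\kappa)>\tfrac12\quad(q/2\le k<q).
\]
This implies \eqref{u1}. If $0<a<q$ and $a\ne q/2$, then $v(u_a-u_{a-1})>\frac12$,
so $v(u_{a-1}u_a-1)>\frac12$ by \eqref{u1}. Thus $1+u_{q-1}u_{a-1}u_a$ differs from
$\kappa$ by a number of valuation $>\frac12$.
\end{proof}

\section{The values of $P_n$ at a zero of $P_m$}
We can now state the full result.

\begin{theorem}\label{exact}
Let $x\ne0$ be a zero of $P_m$, with $q,i,c,r$ as in \eqref{setup}. Let $n\ge0$,
$n\ne m$, and let $d$ be the largest multiple of $2q$ with $d\le n$. If $n<d+q$
then $v(P_n(x))=e(d)$. Otherwise write $n=d+q+s$ with $0\le s<q$, and put
\[
A:=v(d-c)+1-i,\qquad
B:=\min\{\,i-v(a)\mid a\in\mathbb Z,\ \min(r,s)<a\le\max(r,s)\,\},
\]
with $A=\infty$ if $d=c$, and $B=\infty$ if $s=r$. Then
\begin{equation}\label{formula}
v(P_n(x))=e(d)+
\begin{cases}
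\min(A,B)&\text{if }A\ne B,\\
A+\tfrac12&\text{if }A=B.
\end{cases}
\end{equation}
\end{theorem}

Since $n\ne m$, at least one of $A$ and $B$ is finite. So $v(P_n(x))$ is finite in
all cases, and Theorem \ref{main} follows. The case $n<d+q$ is contained in
Proposition \ref{size}. It remains to prove \eqref{formula}.

\begin{remark}
For $m=2$ we have $x^2=\frac13$, $q=2$ and
\[
P_3(x)=-\tfrac23\,x,\qquad P_6(x)=\tfrac29,\qquad P_7(x)=\tfrac59\,x,\qquad
P_{10}(x)=-\tfrac{65}{243}.
\]
The corresponding triples $(e(d),A,B)$ are $(0,\infty,1)$, $(-1,2,\infty)$,
$(-1,2,1)$ and $(-3,3,\infty)$. They give the correct valuations $1,1,0,0$.

For $m=4$ we have $q=4$. The number $z:=4/(x^2-1)$ satisfies $z^2+20z+70=0$, so
$v(z)=\frac12$. Division with remainder gives
\[
z^6P_{12}(x)=-16\,(102459+22644\,z),\qquad
z^6P_{13}(x)=-16\,x\,(124950+27549\,z).
\]
Hence $v(P_{12}(x))=1$ and $v(P_{13}(x))=\frac32$, in agreement with the triples
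$(-1,2,\infty)$ and $(-1,2,2)$.
\end{remark}

\section{Uniform behaviour near the boundary}
For each multiple $d\ge0$ of $2q$ define the normalized sequence
\[
U^d_k:=p_{d+k}/p_d\qquad(k\ge-d-1).
\]
Here $p_d\ne0$ by Proposition \ref{size}. The sequence $U^d$ satisfies \eqref{rec}
with parameter $d$ for $k\ge-d$, and $U^d_0=1$. By the same proposition,
\begin{equation}\label{past}
U^d_k\equiv0\pmod2\qquad(k<0).
\end{equation}
We will describe the block $U^d_0,\ldots,U^d_{2q-1}$, uniformly in $d$.

\subsection{From degree $d$ to degree $d+q$}
The next proposition is the required continuity at parameter $0$.

\begin{proposition}\label{cont}
Let $b\ge0$ be a multiple of $q$. Let $Z$ satisfy \eqref{rec} with parameter $b$
for $k\ge0$, with $Z_0=1$ and $Z_{-1}$ integral. Then $Z_k\equiv u_k\pmod2$ for
$0\le k<q$. If $b$ is a multiple of $2q$, then these congruences hold modulo $4$,
and moreover $Z_q\equiv u_q\pmod 2$.
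\end{proposition}

\begin{proof}
Apply Proposition \ref{green} to $u$ and $Z$, with parameters $0$ and $b$ and with
$k_0=0$. We have $W_0=b\,\nabla Z_0$ and
\[
W_k=(b+k)(u_{k-1}Z_k-u_kZ_{k-1})+b\,Z_{k-1}\nabla u_k+b\,\nabla u_k\nabla Z_k .
\]
So for $1\le k\le q$ formula \eqref{G} becomes
\begin{equation}\label{step}
u_{k-1}(Z_k-u_k)=u_k(Z_{k-1}-u_{k-1})+\frac b{b+k}\,R_k,
\end{equation}
where
\[
R_k:=\nabla Z_0-Z_{k-1}\nabla u_k+\sum_{a=1}^{k-1}\nabla u_a\nabla Z_a
+4y\sum_{a=0}^{k-1}u_aZ_a .
\]
By Proposition \ref{model}, $u_{k-1}$ is a unit and $u_0,\ldots,u_k$ are integral.
Since $4y$ is integral, $R_k$ is integral as soon as $Z_{-1},\ldots,Z_{k-1}$ are.
For $0<k<q$ the number $b/(b+k)$ has valuation $v(b)-v(k)$. This is at least $1$,
and it is at least $2$ if $2q$ divides $b$. In the latter case $b/(b+q)$ has
valuation at least $1$. All assertions now follow from \eqref{step} by induction
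on $k$.
\end{proof}

In view of \eqref{past} the proposition applies to $U^d$:
\begin{equation}\label{first}
U^d_k\equiv u_k\pmod4\quad(0\le k<q),\qquad U^d_q\equiv u_q\pmod2 .
\end{equation}

\subsection{From degree $d+q$ to degree $d+2q$}
Let $Z^d$ be the solution of \eqref{rec} with parameter $d+q$ and with
$Z^d_{-1}=Z^d_0=1$. By Proposition \ref{cont},
\begin{equation}\label{Z}
Z^d_k\equiv u_k\pmod2\qquad(0\le k<q).
\end{equation}
In particular these numbers are units. The sequence $k\mapsto U^d_{q+k}$ satisfies
the same recurrence. So the last statement of Proposition \ref{green} gives
\begin{equation}\label{cas}
(d+q+k)\big(Z^d_{k-1}U^d_{q+k}-Z^d_kU^d_{q+k-1}\big)=(d+q)\,\nabla U^d_q
\qquad(k\ge0).
\end{equation}
Divide by $(d+q+k)Z^d_{k-1}Z^d_k$ and sum. For $0\le k<q$ we obtain
\begin{equation}\label{second}
\frac{U^d_{q+k}}{Z^d_k}=U^d_q+\nabla U^d_q\sum_{a=1}^kt^d_a,\qquad
t^d_a:=\frac{d+q}{(d+q+a)\,Z^d_{a-1}Z^d_a}\,.
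\end{equation}
For $0<a<q$ we have $v(d+q+a)=v(a)<i=v(d+q)$. Hence, by \eqref{Z} and \eqref{u1},
\begin{equation}\label{t}
t^d_a=2^{\,i-v(a)}\,\tau^d_a\quad\text{with}\quad
\tau^d_a\equiv u_{a-1}u_a\pmod2 .
\end{equation}
Thus $t^d_a\equiv0\pmod2$, and the class of $t^d_a$ modulo $4$ does not depend
on $d$.

Now we use that $p_m=0$, that is, $U^c_{q+r}=0$.

\begin{proposition}\label{small}
For every multiple $d\ge0$ of $2q$ we have
\begin{align}
U^d_k&\equiv0\pmod2\qquad(q\le k<2q),\label{s1}\\
\nabla U^d_q&\equiv u_{q-1}\pmod2,\label{s2}\\
U^d_{-1}&\equiv0\pmod4.\label{s3}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{first}, $\nabla U^d_q$ is integral. So \eqref{second}, \eqref{t} and
\eqref{first} give $U^d_{q+k}/Z^d_k\equiv u_q\pmod2$ for all $d$ and $0\le k<q$.
The choice $d=c$, $k=r$ shows that $u_q\equiv0\pmod2$. This proves \eqref{s1}, and
then \eqref{s2} follows from \eqref{first}. Finally, $U^0_{-1}=0$, while for $d>0$
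\[
U^d_{-1}=U^d_{-2q}\;U^{d-2q}_{2q-1}.
\]
Both factors are $\equiv0\pmod2$, by \eqref{past} and \eqref{s1}.
\end{proof}

\section{Comparison of two blocks}
Let $n=d+q+s$ be as in Theorem \ref{exact}. Write $U:=U^c$ and $V:=U^d$. Since
$P_n(x)=p_d\,V_{q+s}$ and $v(p_d)=e(d)$, we have to find $v(V_{q+s})$. We go from
$m=c+q+r$ to $n$ by way of the degree $d+q+r$.

\subsection{From degree $c+q+r$ to degree $d+q+r$}

\begin{proposition}\label{shift}
If $d\ne c$ then $V_{q+r}/Z^d_r=2^A\,\varepsilon$ with $\varepsilon\equiv1\pmod2$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{green} to $U$ and $V$ with $k_0:=-\min(c,d)$. If $c<d$ then
$c+k_0=0$ and $U_{k_0-1}=0$. If $d<c$ then $d+k_0=0$ and $V_{k_0-1}=0$. In both
cases $W_{k_0}=(d-c)\nabla U_{k_0}\nabla V_{k_0}$. Hence $W_{q+r}=(d-c)J$, where
\begin{equation}\label{J}
J:=\sum_{k=k_0}^{q+r}\nabla U_k\nabla V_k+4y\sum_{k=k_0}^{q+r-1}U_kV_k .
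\end{equation}
On the other hand, $U_{q+r}=0$ gives $W_{q+r}=m\,U_{q+r-1}V_{q+r}$. By \eqref{cas},
with $c$ in place of $d$ and with $k=r$, it also gives
$m\,Z^c_r\,U_{q+r-1}=-(c+q)\nabla U_q$. Therefore
\begin{equation}\label{key}
\frac{V_{q+r}}{Z^d_r}=-\,\frac{d-c}{c+q}\cdot\frac{Z^c_r}{Z^d_r}\cdot
\frac J{\nabla U_q}\,.
\end{equation}
The first fraction on the right is rational, of valuation $A-1\ge1$. The second
fraction is $\equiv1\pmod2$ by \eqref{Z}. By \eqref{s2}, $\nabla U_q$ is a unit
which is $\equiv u_{q-1}\pmod2$. So it suffices to prove that
\begin{equation}\label{goal}
J\equiv2u_{q-1}\pmod4 .
\end{equation}

By \eqref{past}, \eqref{first}, \eqref{s1} and \eqref{u1},
\begin{equation}\label{even}
\sum_{k=k_0}^{q+r-1}U_kV_k\equiv\sum_{k=0}^{q-1}u_k^2\equiv q\equiv0\pmod2 .
\end{equation}
Since $v(4y)\ge\frac32$, the second term of \eqref{J} vanishes modulo $4$. In the
first sum of \eqref{J} the terms with $k<0$ vanish modulo $4$ by \eqref{past}, and
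those with $k>q$ by \eqref{s1}. For the other terms, \eqref{s3}, \eqref{first} and
\eqref{s1} give, modulo $4$,
\[
\nabla U_k\nabla V_k\equiv
\begin{cases}
1&(k=0),\\
(\nabla u_k)^2&(0<k<q),\\
u_{q-1}^2-u_{q-1}(U_q+V_q)&(k=q).
\end{cases}
\]
From $u_{q-1}=1+\sum_{0<k<q}\nabla u_k$ we get
\[
1+\sum_{0<k<q}(\nabla u_k)^2+u_{q-1}^2
=2u_{q-1}+2\sum_{0<k\le l<q}\nabla u_k\nabla u_l .
\]
Each product in the last sum has valuation at least $1$, by \eqref{u1}. Hence
\begin{equation}\label{J4}
J\equiv u_{q-1}\,(2-U_q-V_q)\pmod4 .
\end{equation}

It remains to show that $U_q+V_q\equiv0\pmod4$. By \eqref{J4} and \eqref{s1} we
have $J\equiv0\pmod2$. So \eqref{key} gives $V_{q+r}\equiv0\pmod4$. Now
\eqref{second} with $k=r$ yields
\[
U_q=-\nabla U_q\sum_{a=1}^rt^c_a,\qquad
V_q\equiv-\nabla V_q\sum_{a=1}^rt^d_a\pmod4 .
\]
By \eqref{t} the two sums are $\equiv0\pmod2$ and they agree modulo $4$. By
\eqref{s2} the units in front of them agree modulo $2$. Thus
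$U_q\equiv V_q\pmod4$, and $U_q+V_q\equiv2U_q\equiv0\pmod4$. This proves
\eqref{goal}.
\end{proof}

\subsection{From degree $d+q+r$ to degree $d+q+s$}

\begin{proof}[Proof of \eqref{formula}]
If $s=r$, then $d\ne c$ and $B=\infty$, and Proposition \ref{shift} gives
$v(V_{q+s})=A$.

Let $s\ne r$, and let $I$ be the set of integers $a$ with
$\min(r,s)<a\le\max(r,s)$. By \eqref{second},
\[
\frac{V_{q+s}}{Z^d_s}=\frac{V_{q+r}}{Z^d_r}\pm\nabla V_q\sum_{a\in I}t^d_a .
\]
Between two odd multiples of $2^j$ lies a multiple of $2^{j+1}$. So there is exactly
one $h\in I$ of maximal valuation, and $B=i-v(h)$. By \eqref{t}, all terms $t^d_a$
with $a\in I$, $a\ne h$ have valuation at least $B+1$. Together with \eqref{s2}
this gives
\begin{equation}\label{last}
\frac{V_{q+s}}{Z^d_s}=\frac{V_{q+r}}{Z^d_r}+2^B\eta\quad\text{with}\quad
\eta\equiv u_{q-1}u_{h-1}u_h\pmod2 .
\end{equation}
Here $\eta$ and $Z^d_s$ are units. The first term on the right is $0$ if $d=c$, and
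it is $2^A\varepsilon$ otherwise. Hence $v(V_{q+s})=\min(A,B)$ if $A\ne B$.

Finally let $A=B$. Since $2q$ divides $d-c$, we have $A\ge2$. So $v(h)\le i-2$,
and therefore $h\ne q/2$. By Proposition \ref{shift} and \eqref{last},
\[
\frac{V_{q+s}}{Z^d_s}=2^A(\varepsilon+\eta),\qquad
\varepsilon+\eta\equiv1+u_{q-1}u_{h-1}u_h\pmod2 .
\]
Now \eqref{u2} gives $v(\varepsilon+\eta)=\frac12$, so $v(V_{q+s})=A+\frac12$.
\end{proof}

This completes the proof of Theorem \ref{exact}, and hence of Theorem \ref{main}.

\section{Discussion}
I conclude with some comments and open problems.
\begin{enumerate}
\item
The exceptional zero $x=0$ corresponds to $q=1$. Then the last congruence in
\eqref{even} fails and $4y$ has valuation $1$. The two terms of \eqref{J} can then
cancel, as they must, since all $P_n$ of odd degree vanish at $0$.
\item
Summation of Theorem \ref{exact} over the zeros of $P_m$ determines the exact power
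of $2$ in the resultant of $P_m$ and $P_n$, after removal of the factors $x$. It
would be interesting to have comparable information at odd primes.
\item
Stieltjes' irreducibility conjecture is not settled here. What follows from Theorem
\ref{main} is that an irreducible polynomial which is not a multiple of $x$ divides
at most one Legendre polynomial.
\item
The analogue of Theorem \ref{main} for Gegenbauer polynomials
$P_n^{(\alpha,\alpha)}$ is false for $\alpha=\pm\frac12$. For positive integers
$\alpha$ the recurrence coefficients can still be taken linear in the degree, but
the Newton polygons are less regular. I do not know whether the theorem holds in
these cases.
\end{enumerate}

\end{document}
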